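\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CP}{\mathbb{CP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Five-manifolds, strings and bands]{Five-manifolds with fundamental group of odd prime order are classified by strings and bands}
\author{Claude}
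\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify closed smooth $5$-manifolds with fundamental group $\Z/p$, for $p$ an odd prime, and determine which values of the invariants occur. No hypothesis is placed on $\pi_2$. The main invariant records how the $p$-adic chain complex of the universal cover, with its Poincar\'e duality, splits into strings and bands. This extends results of Smale, Barden, Wall, and Ottenburger. As an application, we determine exactly which simply connected $5$-manifolds admit a free action of $\Z/p$.
\end{abstract}

\maketitle

\section{Introduction}

Closed simply connected $5$-manifolds were classified by Smale \cite{Sma} and Barden \cite{Bar}. Such a manifold is determined by $H_2$ and a number $i\in\{0,1,\dots,\infty\}$ extracted from $w_2$, and the pairs that occur are known. The list has become a basic tool in Einstein, Sasakian and contact geometry. For example, Koll\'ar used it to decide which of these manifolds carry a fixed point free circle action \cite{Kol}.

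The corresponding problem for a nontrivial fundamental group has been solved under restrictions on $\pi_2$. Wall classified fake lens spaces of odd order, where $\pi_2=0$ \cite[14E]{Wal}. Hambleton and Su treated orientable manifolds in which $\pi_1=\Z/2$ acts trivially on a torsion free $\pi_2$ \cite{HS}. Ottenburger treated a class of manifolds with finite cyclic $\pi_1$ and $\pi_2=\Z$ \cite{Ott}, and Kreck and Su treated free fundamental groups with $\pi_2$ torsion free \cite{KS}. As far as we know, there was no nontrivial finite group for which a complete list was available. We give one for every group $G$ of odd prime order $p$.

A \emph{polarized manifold} is a closed connected oriented smooth $5$-manifold $M$ with an identification $\pi_1(M)=G$. Diffeomorphisms are required to preserve both choices. We use three invariants. The \emph{local type} (Def.~\ref{def:type}) consists of a combinatorial \emph{symbol} (Def.~\ref{def:symbol}), the prime-to-$p$ torsion of $\pi_2(M)$, and Barden's invariant of the universal cover. Two manifolds of the same local type have a \emph{difference} $d(M',M)$ in an explicit abelian group $\Theta$ (Def.~\ref{def:theta}), which combines Reidemeister torsion with an idele class. The last invariant is the Atiyah--Singer invariant $\rho(M)\in\Q(\zeta)$, where $\zeta=e^{2\pi i/p}$. Let $\Sigma\cong\Z^{(p-1)/2}$ be the lattice of multisignatures in $\Z[\zeta]$.

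\begin{theorem}\label{thm:main}
Let $p$ be an odd prime.
\begin{enumerate}
\item Polarized manifolds $M$ and $M'$ are diffeomorphic if and only if they have the same local type, $d(M',M)=1$, and $\rho(M')=\rho(M)$.
\item A local type occurs if and only if it is admissible (Def.~\ref{def:type}).
\item Fix $M$ and $\theta\in\Theta$. There are manifolds $M'$ with the local type of $M$ and $d(M',M)=\theta$. Their $\rho$-invariants fill exactly $p$ cosets of $\Sigma$.
\end{enumerate}
\end{theorem}

The statement simplifies when $\pi_2$ is concentrated at $p$.

\begin{corollary}\label{cor:finite}
A polarized manifold whose $\pi_2$ is a finite $p$-group is determined by its symbol, its Reidemeister torsion and its $\rho$-invariant. The symbols that occur are exactly those consisting of a closed root and bands.
\end{corollary}

A list exists because $\Z_p[G]$ consists of two discrete valuation rings glued over their residue field. Modules and complexes over such rings split into strings and bands \cite{GP,NR,Lev,BD}. We classify the Poincar\'e duality structures on these complexes, compute the determinants of their isometries, and show that every such structure comes from a manifold. The passage from algebra to diffeomorphisms follows Kreck's strategy \cite{Kre}, as do \cite{HS,Ott}. Politarczyk has recently shown that a linking form invariant under an automorphism $t$ of finite order is determined by its module when $t\pm1$ are invertible \cite{Pol}. At the prime $p$ we are in the opposite situation, and the duality carries additional invariants.

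The realization statement also settles the existence problem for free actions.

\begin{theorem}\label{thm:actions}
Let $p$ be an odd prime and let $N$ be a closed simply connected $5$-manifold. Then $N$ admits no smooth free action of $\Z/p$ if and only if $H_2(N)$ is finite with $p$-primary part $(\Z/p)^{2s}$, where the remainder of $s$ modulo $p$ exceeds $p/2$.
\end{theorem}

For instance, the spin manifolds with $H_2=(\Z/3)^2$ and $(\Z/3)^6$ have free actions of $\Z/3$, while the one with $H_2=(\Z/3)^4$ does not. Our arguments divide by $2$ in $\Z_p$, and we make no claim about $p=2$.

\subsection*{Organization}
Section~\ref{sec:background} fixes notation and recalls the results we use. Section~\ref{sec:strings} splits complexes over $\Z_p[G]$ into strings and bands, and Section~\ref{sec:algebra} adds duality. Section~\ref{sec:manifolds} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:finite}. Section~\ref{sec:examples} contains examples and the proof of Theorem~\ref{thm:actions}.

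\section{Background on complexes and five-manifolds}\label{sec:background}

\subsection{Complexes}
Let $t$ generate $G$, and put $\Lambda=\Z[G]$, $K=\Q(\zeta)$ and $\OO=\Z[\zeta]$, so that $\Q[G]=\Q\times K$. A bar denotes the involution $t\mapsto t^{-1}$. A subscript $\ell$ denotes completion at a prime $\ell$, and a subscript $\Q$ denotes rationalization. In $R=\Lambda_p$, put
\[
U=1+t+\dots+t^{p-1},\qquad V=t-t^{-1}.
\]
Then $UV=0$, $\bar U=U$, $\bar V=-V$, and $\mathfrak m=(U,V)$ is the maximal ideal. The ring $R$ is the fiber product over $\F_p$ of $R/V=\Z_p$ and $R/U=\Z_p[\zeta]$, whose uniformizers are $U$ and $V$ respectively.

Complexes over $\Lambda$ or $R$ are bounded below and consist of finitely generated projective modules. Bounded ones are called \emph{perfect}. Maps are taken up to homotopy. We write $X\boxtimes X'$ for the $G$-coinvariants of the tensor product over $\Z$ or $\Z_p$. If $X$ is perfect, a class $\varphi\in H_5(X\boxtimes X)$ is the same as a map to $X$ from its dual $X^\dagger=X^{5-*}$. We call $\varphi$ a \emph{form} if this map is an equivalence and transposition fixes $\varphi$. If transposition negates it instead, we call it a \emph{skew form}. A form gives an adjoint involution $*$ on $\End(X)$, and $f\mapsto(1\otimes f)\varphi$ identifies maps $X\to X'$ with $H_5(X\boxtimes X')$. We write $f_*\varphi=(f\otimes f)\varphi$.

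\begin{definition}
A \emph{manifold-like complex} is a perfect complex $X$ over $R$ with $H_n(X)=0$ for $n<0$ and for $n=1$, together with a form $\varphi$ and an isomorphism $\varepsilon\colon H_0(X)\to\Z_p$ onto the trivial module. An \emph{isometry} is an equivalence preserving $\varphi$ and $\varepsilon$.
\end{definition}

For a polarized manifold $M$, let $C(M)$ be the cellular chain complex of the universal cover $\widetilde M$. The image of $[M]$ under the diagonal is a form $\varphi_M$, which makes $C(M)_p$ manifold-like.

\begin{lemma}\label{lem:sqrt}
Let $X$ be perfect over $R$, and let $I$ be an ideal contained in the radical of $\End(X)$. If $\varphi$ and $e\varphi$ are forms and $e\in1+I$, then $s_*\varphi=e\varphi$ for some $s\in1+I$.
\end{lemma}
\begin{proof}
We have $e=e^*$. Since $p$ is odd and $\End(X)$ is finite over $\Z_p$, the binomial series for $s=e^{1/2}$ converges. Then $ss^*=e$.
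\end{proof}

\subsection{Manifolds}
A \emph{Barden triple} $(H,\lambda,w)$ is a finitely generated abelian group, a nonsingular skew-symmetric form $\lambda$ on $\Tors H$ with values in $\Q/\Z$, and a homomorphism $w\colon H\to\Z/2$ with $\lambda(x,x)=w(x)/2$ on $\Tors H$. Its invariant $i$ is $0$ if $w=0$. Otherwise it is the least $n$ such that $w$ is nonzero on an element of order $2^n$, or $\infty$ if there is no such $n$.

\begin{theorem}[\cite{Bar}]\label{thm:barden}
Barden triples are exactly the triples $(H_2,\text{linking form},w_2)$ of closed oriented simply connected $5$-manifolds. They are determined up to isomorphism by $H$ and $i$. Every isomorphism between the triples of two such manifolds is induced by an orientation preserving diffeomorphism.
\end{theorem}

The group $\Wh(G)=\Lambda^\times/\pm G$ injects into $K^\times/\pm\langle\zeta\rangle$ and has trivial involution \cite{Oli}. The determinant gives $\widetilde K_0(\Lambda)\cong\operatorname{Pic}(\Lambda)\cong\Cl(\OO)$ \cite{Rim}.

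\begin{theorem}[{\cite{Bak}, \cite[13A]{Wal}}]\label{thm:L}
We have $L_5^s(\Lambda)=L_5^h(\Lambda)=0$. The multisignature evaluated at $t$ maps $L_6^s(\Lambda)$ onto a lattice $\Sigma\subset\OO$ of rank $(p-1)/2$. Its kernel is the Arf invariant summand $L_6(\Z)=\Z/2$.
\end{theorem}

If $n$ copies of an oriented $5$-manifold $M$ over $BG$ bound $W$ over $BG$, then $\rho(M)=\frac1n\operatorname{Sign}(t,\widetilde W)$ \cite[Section 7]{AS}. Modulo $\OO$, this is a homomorphism on $\Omega_5^{SO}(BG)$. The $G$-signature theorem applied to $D^2\times\CP^2$ gives
\begin{equation}\label{eq:rho}
\rho(S^1\times\CP^2)=\pm\frac{\zeta+1}{\zeta-1}\notin\OO
\end{equation}
when $S^1$ represents $t$.

\section{Strings and bands}\label{sec:strings}

\begin{definition}
A \emph{diagram} is a finite connected graph whose vertices have integer degrees. Each edge runs from some degree $n$ to degree $n-1$ and is labelled $U^a$ or $V^a$ with $a\ge1$. Each vertex meets at most one $U$-edge and at most one $V$-edge. A diagram is a \emph{string} if it is a path, and a \emph{band} if it is a cycle with no nontrivial automorphism.
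\end{definition}

No diagram has a reflection among its automorphisms, since a reflection would reverse an edge or exchange a $U$-edge with a $V$-edge.

Let $L$ be a local system of finite dimensional $\F_p$-vector spaces on a diagram $\Gamma$. Choose bases and lift the edge matrices to $\Z_p$. Place $R^{\operatorname{rank}L}$ at each vertex, and let each edge contribute its label times its matrix to the differential. Since $UV=0$, this defines a complex $X(\Gamma,L)$. We omit $L$ if $\Gamma$ is a string and $L$ has rank one. On an oriented band, the indecomposable local systems are the modules $\F_p[x]/(f^n)$, where $x$ is the monodromy and $f\ne x$ is monic and irreducible.

\begin{theorem}\label{thm:split}
There is an additive functor $\Phi$ from the homotopy category of perfect complexes over $R$ to the direct sum, over all strings and bands $\Gamma$, of the categories of local systems on $\Gamma$. It is full, it reflects isomorphisms, and $\Phi X(\Gamma,L)\cong L$.

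Consequently every perfect complex is uniquely a sum of complexes $X(\Gamma,L)$ with $L$ indecomposable. Their endomorphism rings are local, with residue field $\F_p$ for strings and $\F_p[x]/(f)$ for bands.
\end{theorem}

Splittings of this kind are known \cite{NR,BD}, but we need the functor, so we include a proof. The first step compares two simplified bases over the residue field, as Popovi\'c does for bigraded complexes over $\F[U,V]/(UV)$ \cite{Pop}. The remaining steps are a version of the reduction of nets in \cite{HKK}.

\begin{proof}
\emph{Step 1.} We may restrict to minimal complexes, those with $\partial X\subset\mathfrak mX$. Put $H=X/\mathfrak mX$. Over the discrete valuation ring $R/V$, the complex $X/V$ has a basis in which $\partial$ consists of disjoint arrows $x\mapsto U^ay$. Assign to $x$ the \emph{slot} $\mathrm{out}_a$, to $y$ the slot $\mathrm{in}_a$, and to all other basis elements the slot $\mathrm{free}$. The order
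\[
\mathrm{in}_1<\mathrm{in}_2<\dots<\mathrm{free}<\dots<\mathrm{out}_2<\mathrm{out}_1
\]
filters each $H_n$. The arrows identify the graded piece $\mathrm{out}_a$ of $H_n$ with the piece $\mathrm{in}_a$ of $H_{n-1}$. A graded linear map $H\to H'$ lifts to a chain map $X/V\to X'/V$ exactly when it preserves the filtrations and commutes with these identifications, as one checks on complexes with a single arrow or a single generator. In particular, the structure does not depend on the basis.

The complex $X/U$ gives a second such structure on $H$. Since $X$ is the fiber product of $X/V$ and $X/U$ over $H$, passing to $H$ with both structures is a full functor. It reflects isomorphisms by Nakayama's lemma.

\emph{Step 2.} A \emph{net} is a set of nodes, each with two sides, where each side carries a totally ordered set of slots and some slots are matched in disjoint pairs. A \emph{representation} has a vector space at each node, of finite total dimension, a filtration for each side indexed by its slots, and isomorphisms $\mathrm{gr}_s\cong\mathrm{gr}_{s'}$ for matched slots. Step 1 produces a representation of a net $\NN^0$ whose nodes are the integers.

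The \emph{derived net} has a node for each matched pair $\{s,s'\}$, with sides $s$ and $s'$. The slots of the side $s$ are the pairs $(s,r)$, where $r$ runs in order over the side opposite to $s$ at the old node. The slot $(s,r)$ is matched with $(r,s)$ if $r$ was matched, and is unmatched otherwise. A representation gives one of the derived net: take the spaces $\mathrm{gr}_s\cong\mathrm{gr}_{s'}$ with their induced filtrations and the canonical isomorphisms $\mathrm{gr}_r\mathrm{gr}_s\cong\mathrm{gr}_s\mathrm{gr}_r$. We also set aside the spaces $\mathrm{gr}_r\mathrm{gr}_s$ with $r$ and $s$ both unmatched.

This functor is full and reflects isomorphisms. Indeed, two filtrations on a vector space split simultaneously, so a morphism has components from the summand $(s,r)$ to the summands $(s_1,r_1)$ with $s_1\le s$ and $r_1\le r$. The functor retains the components in which $s_1=s$ is matched, those in which $r_1=r$ is matched, and all diagonal components. The others are unconstrained and may be taken to be zero. The diagonal components detect isomorphisms.

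\emph{Step 3.} Let $\NN^k$ be the $k$th derived net of $\NN^0$. By induction, its nodes are the strings with $k$ edges, its sides are their ends, and its slots are the ways to continue or stop at an end. The spaces set aside in passing to $\NN^{k+1}$ define $\Phi$ on strings with $k$ edges.

The sum of the squares of the dimensions at the nodes does not increase under derivation, so it is eventually constant. From then on, each filtration at a nonzero node is concentrated in one matched slot. The nonzero nodes thus form disjoint cycles, and the representation is a local system on them. A cycle of $n$ distinct nodes of $\NN^k$ lists the $k$-edge subpaths of a periodic path with least period $n$, so it determines a band. Placing each subpath at its midpoint gives a local system on this band, which further derivation does not change. Two distinct bands give disjoint cycles once $k$ is large. This defines $\Phi$ on bands, and Step 2 shows that $\Phi$ is full and reflects isomorphisms.

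For $X(\Gamma,L)$, the space at a node of $\NN^k$ is the sum of the fibers of $L$ over the immersions of that string in $\Gamma$. Hence $\Phi X(\Gamma,L)\cong L$. The last assertions follow because the kernel of a full functor which reflects isomorphisms lies in the radical.
\end{proof}

\section{Classifying manifold-like complexes}\label{sec:algebra}

\subsection{Self-dual summands}
Modulo the radical, a perfect complex over $R$ is a collection of \emph{multiplicity spaces}, one for each indecomposable $Y$, over the residue field of $\End(Y)$. A form pairs the spaces of $Y$ and $Y^\dagger$ perfectly. If $Y\simeq Y^\dagger$, exactly one of three cases occurs \cite{QSS}.
\begin{itemize}
\item The adjoint involution on the residue field is nontrivial. The pairing is hermitian, and we call $Y$ \emph{unitary}.
\item The involution is trivial and $Y$ carries a form. The pairing is symmetric, and we call $Y$ \emph{orthogonal}.
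\item The involution is trivial and $Y$ carries a skew form. The pairing is alternating, and we call $Y$ \emph{symplectic}.
\end{itemize}
For each orthogonal $Y$ we fix one form, which normalizes the pairing.

Let $\Gamma^\dagger$ be obtained from $\Gamma$ by replacing each degree $n$ by $5-n$ and reversing the edges. The dual of a complex on $\Gamma$ is a complex on $\Gamma^\dagger$. An edge with label $e$ is \emph{odd} if $\bar e=-e$, that is, if $e$ is an odd power of $V$. Otherwise it is \emph{even}. A diagram or a complex is \emph{inner} if it lies in degrees $2$ and $3$.

\begin{proposition}\label{prop:types}
Suppose that $\Gamma\cong\Gamma^\dagger$.
\begin{enumerate}
\item If $\Gamma$ is a string, it has a middle edge. The complex $X(\Gamma)$ is orthogonal if this edge is odd, and symplectic otherwise.
\item If $\Gamma$ is an inner band, the isomorphism is a reflection through two edges. Let $Y=X(\Gamma,\F_p[x]/(f^n))$. If both edges are odd, $Y$ is orthogonal. If both are even, $Y$ is symplectic. Otherwise $Y$ is self-dual exactly when $f(x)=f(-x)$, and then it is unitary.
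\end{enumerate}
\end{proposition}
\begin{proof}
The isomorphism is an involution $\sigma$ of the underlying graph. It fixes no vertex, because $5$ is odd.

(1) The involution reflects the path in an edge. The chain $\sum_vc_v\,v\otimes\sigma v$, with $c_v\in\Z_p$, is a cycle exactly when
\[
c_ve+(-1)^{\deg w}c_w\bar e=0
\]
for each edge $v\to w$ with label $e$. There is a solution with all $c_v=\pm1$, unique up to scale, and it is nondegenerate. Transposition replaces $c_v$ by $c_{\sigma v}$. On the middle edge $w=\sigma v$ has degree $2$, so transposition multiplies the solution by $-\bar e/e$.

(2) Suppose that $\sigma$ rotates the cycle by $m$ steps. Degrees alternate, so $m$ is odd. The two kinds of edges alternate, so $m$ is even. Thus $\sigma$ is a reflection through two edges $e_1,e_2$. Put $s_j=-\bar e_j/e_j$.

The dual of an inner complex with matrix $B$ has matrix $-\bar B^T$. The signs on edges exchanged by $\sigma$ cancel, so duality replaces the monodromy $x$ by $s_1s_2x^T$. The lifted monodromy is an endomorphism of $Y$, and it follows that the adjoint involution on the residue field is $x\mapsto s_1s_2x$. This settles the case $s_1\ne s_2$.

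If $s_1=s_2$, put invertible symmetric matrices $B_1,B_2$ on $e_1,e_2$, and signed identity matrices elsewhere so that $B=-s_1\bar B^T$. The monodromy is $\pm B_1^{-1}B_2$, which can be arbitrary because every square matrix over a field is a product of two symmetric ones. If $v_j$ and $v_j'$ are corresponding basis elements in degrees $2$ and $3$, then $\sum_j(v_j\otimes v_j'+s_1v_j'\otimes v_j)$ is a form for $s_1=1$ and a skew form for $s_1=-1$.
\end{proof}

\subsection{Symbols}
A \emph{root} is a string whose first three vertices have degrees $0,1,2$, whose first two edges are labelled $V$ and $U$, and which is of one of two kinds. It is \emph{open} if all further vertices have degree $2$ or $3$. It is \emph{closed} if it is self-dual with odd middle edge, and all vertices except the first two and the last two have degree $2$ or $3$.

\begin{definition}\label{def:symbol}
A \emph{symbol} consists of
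\begin{enumerate}
\item a root $\Gamma_0$, together with an element $\kappa\in\F_p^\times$ if $\Gamma_0$ is closed;
\item multiplicities $m(Y)=m(Y^\dagger)\ge0$ for the inner indecomposables $Y$, almost all zero, and even when $Y$ is symplectic;
\item a sign for each orthogonal inner $Y$ with $m(Y)>0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:symbol}
Isometry classes of manifold-like complexes are in bijection with symbols.
\end{theorem}

We first construct some isometries. Once $X$ is split into strings and bands, $H_*(X)_\Q$ has one summand $\Q_p$ for each vertex without a $U$-edge and one summand $\Q_p(\zeta)$ for each vertex without a $V$-edge.

\begin{lemma}\label{lem:ends}
Let $X$ be manifold-like, and choose one of these summands in degree $0$ or $2$. There is an equivalence preserving $\varphi$ which multiplies it by any prescribed principal unit and fixes the other summands in degrees $0$ and $2$.
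\end{lemma}
\begin{proof}
Suppose that the vertex $v$ has no $U$-edge; the other case is the same. For $c\in UR$, let $z$ send $v$ to $cv$ and all other basis elements to zero. This is a chain map since $UV=0$, and it lies in the radical. Rationally $z^*$ acts only in degree $5-\deg v$. Put $y=z-z^*$. Then $(1+y)(1-y)^{-1}$ preserves $\varphi$ and multiplies the chosen summand by $(1+c)/(1-c)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symbol}]
Take $X$ minimal and split it. Since $H_0=\Z_p$ and $H_1=0$, we have $X_0\cong X_1\cong R$, $\partial X_1=VX_0$ and $\partial X_2=UX_1$. So a single string $\Gamma_0$ accounts for degrees $0$ and $1$, and it begins with edges $V,U$. Dually, $\Gamma_0^\dagger$ accounts for degrees $4$ and $5$. All other summands are inner. If $\Gamma_0\ne\Gamma_0^\dagger$, then $\Gamma_0$ is an open root. Otherwise it is orthogonal, because its multiplicity is one, so it is a closed root. The map $\varepsilon$ identifies the multiplicity space of $\Gamma_0$ with $\F_p$. In the closed case, the pairing on this space is the number $\kappa$.

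Over a finite field of odd order, nonsingular hermitian and alternating pairings are determined by their rank, and symmetric ones by their rank and discriminant. We record the discriminants as signs. Thus symbols classify manifold-like complexes modulo the radical. Every symbol occurs, since we can lift the pairings and average over transposition.

An isometry modulo the radical lifts to an equivalence, which can be corrected to preserve $\varphi$ by Lemma~\ref{lem:sqrt}. The result multiplies $\varepsilon$ by a principal unit, and Lemma~\ref{lem:ends} removes this unit.
\end{proof}

\subsection{Determinants of isometries}
Write $H_2(X)_\Q\cong\Q_p^{r_0}\oplus\Q_p(\zeta)^{r_1}$. The numbers $r_0,r_1$ are read off the symbol by counting ends of strings. Let $E$ be the product of the factor $\Q$ of $\Q[G]$ if $r_0>0$ and the factor $K$ if $r_1>0$. We regard units of $E$ as units of $\Q[G]$ by placing $1$ in any absent factor. An automorphism of $H_2(X)_\Q$ has a determinant in $E_p^\times$.

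Let $\Delta_p$ consist of the units of the maximal order of $E_p$ whose residue lies in the subgroup of $\F_p^\times\times\F_p^\times$ generated by
\begin{itemize}
\item all $(c,c)$, if an inner string with an even number of edges occurs;
\item $(-1,1)$, if an orthogonal inner string ending in $V$-edges occurs;
\item $(1,-1)$, if an orthogonal inner string ending in $U$-edges occurs.
\end{itemize}

\begin{lemma}\label{lem:det}
The isometries of $X$ have open image in $\GL(H_2(X)_\Q)$, and their determinants form the group $\Delta_p$.
\end{lemma}
\begin{proof}
Extend $\gamma\in\GL(H_2(X)_\Q)$ by its inverse dual on $H_3$ and by the identity on $H_0$ and $H_5$. If $\gamma$ is close to $1$, the extension is $(1+y)(1-y)^{-1}$ with $y=-y^*$ small. Since $\End(X)_\Q=\End(H_*(X)_\Q)$, the element $y$ comes from $p\End(X)$, and we may take its lift to be skew. The same formula then gives an isometry of $X$. This proves openness.

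Lemma~\ref{lem:ends} supplies all principal units as determinants. Let $n_0(\Gamma)$ and $n_1(\Gamma)$ count the degree $2$ vertices of a string without a $U$-edge and without a $V$-edge. If an isometry acts by $g_\Gamma$ on the multiplicity spaces, the residue of its determinant is
\[
\prod_\Gamma\bigl((\det g_\Gamma)^{n_0(\Gamma)},(\det g_\Gamma)^{n_1(\Gamma)}\bigr).
\]
This is seen by filtering the two free pieces of Step 1 in the proof of Theorem~\ref{thm:split} by powers of the radical of $\End(X)$. By the proof of Theorem~\ref{thm:symbol}, the $g_\Gamma$ are arbitrary subject to preserving the pairings and to $g_{\Gamma_0}=1$.

If an inner string has an even number of edges, then $(n_0,n_1)$ is $(1,1)$ for one of $\Gamma,\Gamma^\dagger$ and $(0,0)$ for the other. The pair contributes all $(c,c)$. If the number of edges is odd, $\Gamma$ and $\Gamma^\dagger$ have the same $(n_0,n_1)$, namely $(1,0)$ if the end edges are $V$-edges and $(0,1)$ otherwise. Dual pairs and symplectic strings then contribute nothing, and orthogonal strings contribute $\det g_\Gamma=\pm1$.
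\end{proof}

\section{Classifying five-manifolds}\label{sec:manifolds}

\subsection{The invariants}
A \emph{datum} $(A,X,\lambda,w)$ consists of a finitely generated $\Lambda$-module $A$, a manifold-like complex $X$ with an identification $H_2(X)=A_p$, and a $G$-invariant Barden triple $(A,\lambda,w)$ in which $\lambda$ restricts to the linking form of $X$ on $p$-torsion. A polarized manifold has a datum with $A=\pi_2(M)$. The prime-to-$p$ torsion of $A$ splits as $T=T_0\oplus T_1$, where $T_0=T^G$ and $T_1$ is an $\OO[1/p]$-module. Let $\mathfrak t\subset\OO$ be the order ideal of $T_1$.

\begin{definition}\label{def:type}
The \emph{local type} of a datum consists of the symbol of $X$, the isomorphism class of the module $T$, and the invariant $i$. Such a triple is \emph{admissible} if
\begin{enumerate}
\item[(a)] $T_1$ is isomorphic to its complex conjugate;
\item[(b)] some simply connected $5$-manifold has invariants $(\Z^{r_0}\oplus T_0,i)$;
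\item[(c)] $r_1>0$ or $\mathfrak t$ is principal.
\end{enumerate}
\end{definition}

Given two data, a $\Lambda_\ell$-isomorphism $A'_\ell\to A_\ell$ is \emph{good} if $\ell=p$ and it is induced by an isometry, or if $\ell\ne p$ and it preserves $\lambda$ and $w$. For $\ell\ne p$, let $\Delta_\ell$ be the unit group of the maximal order of $E_\ell$.

\begin{lemma}\label{lem:local}
The local types of data are the triples satisfying (a) and (b). Data of the same local type admit good isomorphisms at every prime. The good automorphisms at $\ell$ have determinant group $\Delta_\ell$, and the product of their images over all $\ell$ is open in the finite adelic points of $\GL(A_\Q)$.
\end{lemma}
\begin{proof}
At $p$ we use Theorem~\ref{thm:symbol} and Lemma~\ref{lem:det}. Away from $p$, the splitting $\Lambda[1/p]=\Z[1/p]\times\OO[1/p]$ is orthogonal for $\lambda$. The invariant homomorphisms $w$ and $x\mapsto\lambda(x,x)$ vanish on the second summand. The first summand is governed by Theorem~\ref{thm:barden}.

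On the second summand, the trace and the unit $V$ convert $\lambda$ into a hermitian linking form over $\OO[1/p]$. At a pair of conjugate primes this is just a duality between two modules. At a self-conjugate prime the local ring is unramified quadratic over its fixed ring. The form then diagonalizes because the trace is onto, and it is unique because the norm is onto on units. So the form exists exactly when (a) holds, and it is unique; compare \cite{Pol}.

For $\ell\ne p$, the torsion of $A_\ell$ has a complement which is determined by $r_0$ and $r_1$. Any automorphism of the complement which is congruent to $1$ modulo $2$ gives a good automorphism. This proves the last assertion. Finally, to build $A$ from a triple, choose a $\Q[G]$-form of $H_2(X)_\Q$ and any $\Lambda[1/p]$-lattice in it, take the fiber product of this lattice with $H_2(X)$, and add $T$.
\end{proof}

Let $J$ be the group of finite ideles of $E$, and let $\Delta=\prod_\ell\Delta_\ell$.

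\begin{definition}\label{def:theta}
The group of a local type is
\[
\Theta=\frac{\{(a,x)\in J\times(\Q[G]^\times/\pm G)\ :\ xa\bar a\in\prod_\ell\Lambda_\ell^\times\}}{\{(ue^{-1},e\bar e)\ :\ u\in\Delta,\ e\in E^\times\}}.
\]
Let $M'$ and $M$ have this local type. Choose a $\Q[G]$-isomorphism $g\colon A'_\Q\to A_\Q$ and good isomorphisms $\alpha_\ell$. Extending $g$ by its inverse dual on $H_3$ and by the identity on $H_0$ and $H_5$ gives an equivalence $\hat g\colon C(M')_\Q\to C(M)_\Q$. Let $x$ be its torsion and put $a_\ell=\det(\alpha_\ell g^{-1})$. The \emph{difference} $d(M',M)$ is the class of $(a,x)$.
\end{definition}

Torsion is normalized so that a self-equivalence $h$ has torsion $\prod_n(\det H_nh)^{(-1)^n}$. Thus $xa_\ell\bar a_\ell$ is the torsion of $\hat\alpha_\ell$. It lies in $\Lambda_\ell^\times$ because $\hat\alpha_\ell$ comes from an equivalence over $\Lambda_\ell$: at $p$ by definition, and elsewhere because $\Lambda_\ell$ is a product of discrete valuation rings. Replacing $g$ by $\gamma g$ multiplies $(a,x)$ by $(e^{-1},e\bar e)$ with $e=\det\gamma$. Hence $d$ is well defined by Lemma~\ref{lem:local}, and $d(M'',M)=d(M'',M')\,d(M',M)$. If $f\colon M'\to M$ is a polarized homotopy equivalence, then $d(M',M)=(1,\tau(f))$.

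\subsection{Bordism}
Fix a datum. Let $P$ be the two-stage Postnikov space with $\pi_1=G$, $\pi_2=A$, and the $k$-invariant in $H^3(G;A)=H^3(G;A_p)$ given by $X$. Let $D$ be the truncation of $C(P)$ with homology in degrees at most $2$. Then $D_p$ is also the truncation of $X$. The diagonal induces
\[
\psi\colon H_5(P)\to H_5(D\boxtimes D).
\]
Both groups are finite. Regard $w$ as a class in $H^2(P;\Z/2)$, and let $B$ be the homotopy pullback of $w\colon P\to K(\Z/2,2)$ and $w_2\colon BSO\to K(\Z/2,2)$. Then $\pi_1B=G$, $\pi_2B=A$ and $\pi_3B=0$. Let $\widetilde B$ be its universal cover. If $N$ is oriented and $H^1(N;\Z/2)=0$, a normal $B$-structure on $N$ is determined by a map $N\to P$ which pulls $w$ back to $w_2(N)$.

\begin{lemma}\label{lem:bordism}
The group $\Omega_5(B)$ is finite, and the following hold.
\begin{enumerate}
\item The transfer is an isomorphism $\Omega_5(B)[1/p]\to\Omega_5(\widetilde B)[1/p]^G$.
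\item The map $\Omega_5(B)_p\to H_5(P)_p$ is onto. Its kernel has order $p$ and is detected by $\rho$ modulo $\OO$.
\item The map $\psi$ identifies $H_5(P)_p$ with the symmetric classes in $H_5(D\boxtimes D)_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The space $P$ has no rational homology in odd degrees, which gives finiteness. Part (1) is the usual transfer isomorphism.

The fiber of $B\to P\times BSO$ is $K(\Z/2,1)$, so $\Omega_5(B)_p=\Omega_5^{SO}(P)_p$. By the Atiyah--Hirzebruch spectral sequence, this group maps onto $H_5(P)_p$, and the kernel is a quotient of $H_1(P;\Omega_4^{SO})=\Z/p$ generated by $S^1\times\CP^2$. Now \eqref{eq:rho} gives (2).

For (3), the diagonal and symmetrization give a map $C(P)_p\to\Sym^2D_p$ of complexes over $R$. Put $H^n=H^n(K(A,2);\F_p)$. On the $\F_p$-cohomology of the underlying complexes, this map induces the cup product
\[
\Sym^2(H^0\oplus H^2\oplus H^3)\to H^*.
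\]
The algebra $H^*$ is free graded commutative on $H^2$, $H^3$ and classes of degree at least $2p+1\ge7$ \cite{Car}. So the cup product is bijective in degrees at most $5$ and injective in degree $6$. The mapping cone therefore has no homology in degrees at most $6$, and neither do its coinvariants.
\end{proof}

\subsection{Existence}
A datum determines a perfect complex $C$ over $\Lambda$ with homology $\Z$, $A$, $\Hom(A,\Z)$, $\Z$ in degrees $0,2,3,5$. To obtain it, glue $X$ over $\Lambda_p$ to the sum of these homology modules over the regular ring $\Lambda[1/p]$. The two are identified over the semisimple ring $\Q_p[G]$ by means of $\varepsilon$ and the form on $X$. Let $\beta\colon C\to D$ be the truncation.

The prime of $\OO$ above $p$ is principal, so the class of $C$ in $\widetilde K_0(\Lambda)=\Cl(\OO)$ can be computed from its homology over $\OO[1/p]$. If $\mathfrak a$ is the Steinitz class of $(A/\Tors A)\otimes_\Lambda\OO[1/p]$, we obtain
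\begin{equation}\label{eq:finiteness}
[C]=[\mathfrak a\,\bar{\mathfrak a}\,\mathfrak t^{-1}].
\end{equation}

\begin{lemma}\label{lem:lift}
Let $\varphi$ be a form on $C$, and let $\varphi'$ be a form on a perfect complex $C'$. Let $u\colon C'\to D$ be bijective on homology below degree $2$ and onto on $H_2$, with $u_*\varphi'=\beta_*\varphi$. Then there is a map $q\colon C'\to C$ with $\beta q=u$ and $q_*\varphi'=e\varphi$, where $e\in\End(C)$ induces the identity on homology.
\end{lemma}
\begin{proof}
The cones of $u$ and $\beta$ have homology in degrees at least $3$ and $4$ respectively. Hence the total cofiber of the square
\[
\begin{matrix}
C'\boxtimes C&\longrightarrow&C'\boxtimes D\\
\downarrow&&\downarrow\\
D\boxtimes C&\longrightarrow&D\boxtimes D
\end{matrix}
\]
has homology in degrees at least $7$. It follows that $H_5(C'\boxtimes C)$ maps onto the fiber product of the other three groups $H_5$. Choose a class mapping to $(1\otimes u)\varphi'$ and to $(\beta\otimes1)\varphi$, and write it as $(1\otimes q)\varphi'$. The first condition says that $\beta q=u$. The second then says that $(\beta\otimes1)q_*\varphi'=(\beta\otimes1)\varphi$, that is, $\beta e=\beta$. So $e$ is the identity on $H_0$ and $H_2$. Since $e=e^*$, it is also the identity on $H_3$ and $H_5$.
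\end{proof}

\begin{proposition}\label{prop:exist}
If $[C]$ is trivial, the datum is isomorphic to that of a polarized manifold. Such manifolds realize at least $p$ values of $\rho$ modulo $\OO$.
\end{proposition}
\begin{proof}
Let $N_0$ be a simply connected manifold with triple $(A,\lambda,w)$. Its class in $\Omega_5(\widetilde B)$ is $G$-invariant by Theorem~\ref{thm:barden}. By Lemma~\ref{lem:bordism}, there are $p$ classes in $\Omega_5(B)$ which transfer to $[N_0]$ away from $p$ and whose image in $H_5(D\boxtimes D)_p$ is that of the form on $X$. Their $\rho$-invariants are distinct modulo $\OO$. Represent any one of them by $N\to B$. After surgery below the middle dimension, $\pi_1N=G$ and $\pi_2N\to A$ is onto \cite{Kre}. Let $u\colon C(N)\to D$ be the induced map.

Define a class $\varphi\in H_5(C\boxtimes C)$ by gluing. At $p$, take the form on $X$. Away from $p$, take the evaluation pairings on the torsion free part of homology, and on $T$ take the prime-to-$p$ part of $u_*\varphi_N$, which lies in $\Tor(T,T)_G$. This last class transfers to the class of $N_0$, so it is nondegenerate with linking form $\lambda$. The two descriptions agree over $\Q_p$. Thus $\varphi$ is a form with $\beta_*\varphi=u_*\varphi_N$, and Lemma~\ref{lem:lift} gives $q\colon C(N)\to C$.

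Since $q_*\varphi_N$ is a form, $q$ is the projection of an orthogonal splitting $C(N)\simeq C\oplus F$. The self-dual complex $F$ has no homology below degree $2$, so it is equivalent to a complex $F_3\to F_2$ of finitely generated projective modules. As $[C]$ is trivial, we may take both modules to be free.

Attach $3$-cells to $N$ along spheres representing the images of a basis of $F_2$. A basis of $F_3$ then gives $3$-cycles in the universal cover of the new $3$-skeleton. They are spherical, because $\pi_3\to H_3$ is onto for a simply connected space, and we attach $4$-cells along them. The result is a finite complex $N^+$ whose chain complex is the cone of $F\to C(N)$. Hence $C(N^+)\simeq C$, the inclusion induces $q$, and the image of $[N]$ makes $N^+$ a Poincar\'e complex.

The stable normal bundle of $N$ extends over the $3$-cells because $w_2$ vanishes on the kernel of $\pi_2N\to A$. It extends over the $4$-cells because $\pi_3BSO=0$. So $N\to N^+$ is a degree one normal map. Since $L_5^h(\Lambda)=0$, it is normally bordant to a homotopy equivalence $M\to N^+$. The manifold $M$ has triple $(A,\lambda,w)$, and $\rho(M)\equiv\rho(N)$ modulo $\OO$. Finally, apply Lemma~\ref{lem:sqrt} to the ideal of endomorphisms which vanish on homology. It gives an isometry $X\to C(M)_p$ inducing the identity of $A_p$.
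\end{proof}

\begin{lemma}\label{lem:torsion}
For every polarized manifold $M$ and every $\tau\in\Wh(G)$, there is a polarized homotopy equivalence $M'\to M$ with torsion $\tau$ such that $\rho(M')\equiv\rho(M)$ modulo $\OO$.
\end{lemma}
\begin{proof}
Choose a homotopy equivalence $M\to Z$ with torsion $\tau^{-1}$, where $Z$ is a finite complex. The duality map of $Z$ has torsion $(\tau/\bar\tau)^{\pm1}=1$, so $Z$ is a simple Poincar\'e complex. Since $L_5^s(\Lambda)=0$, the map is normally bordant to a simple equivalence $M'\to Z$.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:global}
If $d(M',M)=1$, there is an isomorphism $\alpha\colon A'\to A$ which is good at every prime and for which $\hat\alpha$ has trivial torsion.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:local}, we can change $g$ and the $\alpha_\ell$ so that $a=1$ and $x=1$. Then $(\alpha_\ell g^{-1})_\ell$ is a finite adelic point of $\SL(A_\Q)=\SL_{r_0}(\Q)\times\SL_{r_1}(K)$. By strong approximation and the openness in Lemma~\ref{lem:local}, it has the form $(k_\ell s)_\ell$, where $s\in\SL(A_\Q)$ and each $k_\ell$ comes from a good automorphism. Replace $\alpha_\ell$ by $k_\ell^{-1}\alpha_\ell$ and $g$ by $sg$. This does not change $x$. Now every $\alpha_\ell$ rationalizes to $g$, so the $\alpha_\ell$ glue to an isomorphism $\alpha$.
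\end{proof}

\begin{proposition}\label{prop:unique}
Suppose that $d(M',M)=1$. Then $\rho(M')-\rho(M)$ is congruent modulo $\OO$ to an integer multiple of $\frac{\zeta+1}{\zeta-1}$. If it lies in $\OO$, then it lies in $\Sigma$. If it is zero, then $M'$ and $M$ are diffeomorphic.
\end{proposition}
\begin{proof}
Form $P$, $D$ and $B$ from the datum of $M$. Take $\alpha$ from Lemma~\ref{lem:global}, and let $h\colon C(M')_p\to C(M)_p$ be an isometry inducing $\alpha_p$. The existence of $h$ shows that $\alpha$ preserves $k$-invariants. So some map $c\colon M'\to P$ induces the identity on $\pi_1$ and $\alpha$ on $\pi_2$.

The maps $C(M')_p\to D_p$ given by $c$ and by $\beta h$ differ by a class in $H^2(M';A_p)$ which vanishes on $\pi_2$. This class comes from $H^2(G;A_p)=H^2(G;A)$, so we can change $c$ on the $2$-cells to make the two maps agree. By Lemma~\ref{lem:bordism}(3), the manifolds $M'$ and $M$ now define the same class in $H_5(P)_p$.

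Since $\alpha$ preserves $w$, the map $c$ gives a normal $B$-structure. Since $\alpha$ is an isomorphism of Barden triples, $\widetilde M'$ and $\widetilde M$ define the same class in $\Omega_5(\widetilde B)$ by Theorem~\ref{thm:barden}. Therefore $[M']-[M]$ lies in the kernel of order $p$ described in Lemma~\ref{lem:bordism}(2). This proves the first assertion.

If $\rho(M')-\rho(M)\in\OO$, there is a $B$-bordism $W$ between the two manifolds. By surgery in the interior, make $W\to B$ bijective on $\pi_1$ and $\pi_2$. Then $(W,M)$ and $(W,M')$ are $2$-connected. By duality, $H_*(W,M;\Lambda)$ is concentrated in degree $3$ and is stably free. After connected sums with $S^3\times S^3$ it is free. A basis lifts to $\pi_3W$ because $\pi_2M\to\pi_2W$ is injective. Hence
\[
W\simeq M\vee S^3\vee\dots\vee S^3.
\]
Let $r\colon W\to M$ collapse the spheres. Its restriction $f\colon M'\to M$ has degree one and induces the identity on $\pi_1$ and $\alpha$ on $\pi_2$. By duality it is a homotopy equivalence. It is simple, since it rationalizes to $\hat\alpha$.

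As $\pi_3BSO=0$, the stable normal bundle of $W$ is pulled back from $M$ along $r$. Thus $r$ gives a degree one normal map $W\to M\times I$ which restricts to the identity and to $f$ on the boundary. Its obstruction in $L_6^s(\Lambda)$ has multisignature $\pm(\rho(M')-\rho(M))$, which therefore lies in $\Sigma$. If this vanishes, only the Arf invariant remains, by Theorem~\ref{thm:L}. We remove it by a connected sum with a suitably framed $S^3\times S^3$. Surgery now turns $W$ into an $s$-cobordism, which is a product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) A diffeomorphism preserves the invariants, and the converse is Proposition~\ref{prop:unique}.

(2) The local type of a manifold satisfies (a) and (b) by Lemma~\ref{lem:local}, and (c) by \eqref{eq:finiteness}. Conversely, take a datum of an admissible local type. If $r_1=0$, then $[C]$ is trivial by (c). If $r_1>0$, the construction in Lemma~\ref{lem:local} allows any Steinitz class $\mathfrak a$. The ideal $\mathfrak t=\bar{\mathfrak t}$ is prime to $p$, so it is extended from the real subfield $K^+$. The norm $\Cl(K)\to\Cl(K^+)$ is onto \cite[Theorem 10.1]{Was}, so we can choose $\mathfrak a$ to make \eqref{eq:finiteness} trivial. Now apply Proposition~\ref{prop:exist}.

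(3) Represent $\theta$ by $(a,x)$, and choose a finite adelic point $(\gamma_\ell)$ of $\GL(A_\Q)$ with determinant $a$. Put
\[
A'=\Bigl\{(v,(y_\ell))\in A_\Q\times\prod_\ell A_\ell\ :\ \gamma_\ell v=y_\ell\otimes1\text{ for all }\ell\Bigr\}.
\]
This is an extension of a lattice by $\Tors A$. The projections give isomorphisms $g\colon A'_\Q\to A_\Q$ and $\alpha_\ell\colon A'_\ell\to A_\ell$ with $\alpha_\ell g^{-1}=\gamma_\ell$. Transport $X$, $\lambda$ and $w$ along the $\alpha_\ell$ to obtain a datum, with complex $C'$. Under $\hat g$, the invertible module $\det C'$ becomes $(a\bar a)^{-1}\det C(M)=x\det C(M)$, which is free. So $[C']$ is trivial.

Proposition~\ref{prop:exist} gives manifolds $M'$ with $p$ distinct values of $\rho$ modulo $\OO$. Each has $d(M',M)=(a,x')$ for some $x'$, and $x'/x$ lies in $\Lambda^\times/\pm G=\Wh(G)$. By Lemma~\ref{lem:torsion} we can arrange that $x'=x$. Wall's realization theorem \cite[Theorem 5.8]{Wal} changes $\rho(M')$ by any element of $\Sigma$ within a simple homotopy type. So at least $p$ full cosets of $\Sigma$ occur. By Proposition~\ref{prop:unique}, no more than $p$ occur.
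\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
An inner string or an open root has an end in degree $2$ or $3$, so it or its dual contributes to $r_0+r_1$. Hence $r_0=r_1=0$ exactly for the symbols in the statement. With $T=0$ and $i=0$, they are all admissible. Here $\Theta=\Wh(G)$, and the image of $d(M',M)$ in $K^\times/\pm\langle\zeta\rangle$ is the ratio of the Reidemeister torsions.
\end{proof}

\section{Examples and free actions}\label{sec:examples}

\subsection{Small homotopy groups}
For $j\ge0$, let $\Gamma_{(j)}$ be the closed root with edges $V,U,V^{2j+1},U,V$. Let $Y_j$ be the inner string with the single edge $V^{2j+1}$, which is orthogonal. Their second homology modules are $VR/V^{2j+1}R\cong\Z_p[\zeta]/(V^{2j})$ and $R/V^{2j+1}R$. For $2j\le p-1$, the underlying groups are
\begin{equation}\label{eq:blocks}
H_2(X(\Gamma_{(j)}))\cong(\Z/p)^{2j},\qquad H_2(Y_j)\cong\Z_p\oplus(\Z/p)^{2j}.
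\end{equation}

If $\pi_2=0$, the symbol is $(\Gamma_{(0)},\kappa)$, and Corollary~\ref{cor:finite} recovers Wall's classification of five-dimensional fake lens spaces. If $\pi_2=\Z$, there are $2(p-1)+1$ symbols. One is the open root $V,U,V$. The others consist of $(\Gamma_{(0)},\kappa)$ and one copy of $Y_0$ with a sign. All of these have the same Postnikov $2$-type, since $H^3(G;\Z)=0$.

\subsection{Free actions}
For a non-zero-divisor $y\in\mathfrak m$, let $Z(y)$ be the sum of the inner complex $R\xrightarrow{y}R$ and its dual, with the hyperbolic form. As a group, $H_2(Z(y))\cong(R/y)^2$. For $y=p$ we have $R/y\cong(\Z/p)^p$.

\begin{lemma}\label{lem:band}
For $k\ge1$ and $1\le j\le p-1$, there is $c\in\Z_p^\times$ such that
\[
R/(U^k+cV^j)\cong\Z/p^{k+1}\oplus(\Z/p)^{j-1}
\]
as an abelian group.
\end{lemma}
\begin{proof}
The submodule generated by $V$ is $VR/V^{j+1}R\cong(\Z/p)^j$, and the quotient by it is $\Z/p^k$, generated by $1$. The element $p^k$ lies in this submodule, where it is represented by $p^k-cV^j\in\Z_p[\zeta]$. This has valuation exactly $j$ unless $k=1$ and $j=p-1$, and in that case we can choose $c$ so that it does. So $1$ has order $p^{k+1}$, and the claim follows.
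\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:actions}]
Let $H_2(N)$ have rank $r$ and $p$-primary torsion $S\oplus S$, and let $s$ be the number of summands $\Z/p$ in $S$.

Suppose first that $r=0$, that $S=(\Z/p)^s$, and that $G$ acts freely. The $p$-adic chain complex of $N$ is perfect, with homology $\Z_p$, $A_p$, $\Z_p$ in degrees $0,2,5$. Its Tate hypercohomology vanishes, so there is an exact sequence
\[
0=\widehat H^{-3}(G;\Z_p)\to\widehat H^0(G;A_p)\to\widehat H^4(G;\Z_p)=\Z/p.
\]
Hence $t$ has at most one Jordan block of size less than $p$ on $A_p$. Since $t$ preserves the alternating linking form, blocks of each odd size occur in pairs. Thus $2s=2j+2mp$ with $0\le2j\le p-1$, and the remainder of $s$ modulo $p$ is less than $p/2$.

In all other cases we construct a manifold-like complex $X$ with $r_1=0$ and $H_2(X)\cong\Z_p^r\oplus S\oplus S$. This suffices. Indeed, let $T$ be the prime-to-$p$ torsion of $H_2(N)$ with the trivial action, and let $i$ be the invariant of $N$. The resulting local type is admissible, so it is realized by a manifold $M$. Then $\widetilde M$ is diffeomorphic to $N$ by Theorem~\ref{thm:barden}.

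Write $s=mp+s'$ with $0\le s'<p$. Start with the orthogonal sum of $X(\Gamma_{(0)})$, $r$ copies of $Y_0$, $m$ copies of $Z(p)$, and one complex $Z(U^k+V)$ for each summand $\Z/p^{k+1}$ of $S$ with $k\ge1$. It remains to add $(\Z/p)^{2s'}$, which we do using \eqref{eq:blocks} and Lemma~\ref{lem:band}.
\begin{itemize}
\item If $s'\le(p-1)/2$, replace the root by $\Gamma_{(s')}$.
\item If $s'>(p-1)/2$ and $r>0$, replace the root by $\Gamma_{((p-1)/2)}$ and one copy of $Y_0$ by $Y_{s'-(p-1)/2}$.
\item If $s'>(p-1)/2$ and $S$ has a summand $\Z/p^{k+1}$ with $k\ge1$, replace the root by $\Gamma_{(1)}$ and the corresponding $Z(U^k+V)$ by $Z(U^k+cV^{s'})$.
\end{itemize}
This covers every case outside the stated exception.
\end{proof}

\begin{thebibliography}{HKK17}

\bibitem[AS68]{AS} M.~F. Atiyah and I.~M. Singer. The index of elliptic operators III. \emph{Ann. of Math.} 87 (1968), 546--604.

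\bibitem[Bak75]{Bak} A. Bak. Odd dimension surgery groups of odd torsion groups vanish. \emph{Topology} 14 (1975), 367--374.

\bibitem[Bar65]{Bar} D. Barden. Simply connected five-manifolds. \emph{Ann. of Math.} 82 (1965), 365--385.

\bibitem[BD04]{BD} I. Burban and Yu. Drozd. Derived categories of nodal algebras. \emph{J. Algebra} 272 (2004), 46--94.

\bibitem[Car55]{Car} H. Cartan. \emph{Alg\`ebres d'Eilenberg--Mac Lane et homotopie}. S\'eminaire Henri Cartan 7, 1954/55.

\bibitem[GP68]{GP} I.~M. Gelfand and V.~A. Ponomarev. Indecomposable representations of the Lorentz group. \emph{Russian Math. Surveys} 23 (1968), 1--58.

\bibitem[HKK17]{HKK} F. Haiden, L. Katzarkov, and M. Kontsevich. Flat surfaces and stability structures. \emph{Publ. Math. IH\'ES} 126 (2017), 247--318.

\bibitem[HS13]{HS} I. Hambleton and Y. Su. On certain 5-manifolds with fundamental group of order 2. \emph{Q. J. Math.} 64 (2013), 149--175.

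\bibitem[Kol06]{Kol} J. Koll\'ar. Circle actions on simply connected 5-manifolds. \emph{Topology} 45 (2006), 643--671.

\bibitem[Kre99]{Kre} M. Kreck. Surgery and duality. \emph{Ann. of Math.} 149 (1999), 707--754.

\bibitem[KS17]{KS} M. Kreck and Y. Su. On 5-manifolds with free fundamental group and simple boundary links in $S^5$. \emph{Geom. Topol.} 21 (2017), 2989--3008.

\bibitem[Lev81]{Lev} L.~S. Levy. Mixed modules over $\Z G$, $G$ cyclic of prime order, and over related Dedekind pullbacks. \emph{J. Algebra} 71 (1981), 62--114.

\bibitem[NR69]{NR} L.~A. Nazarova and A.~V. Roiter. Finitely generated modules over a dyad of two local Dedekind rings, and finite groups with an abelian normal divisor of index $p$. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 33 (1969), 65--89.

\bibitem[Oli88]{Oli} R. Oliver. \emph{Whitehead groups of finite groups}. Cambridge University Press, 1988.

\bibitem[Ott26]{Ott} S. Ottenburger. A classification of 5-dimensional manifolds, homogeneous souls of codimension two and non-diffeomorphic pairs. \emph{Math. Ann.} 394 (2026), article 56.

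\bibitem[Pol26]{Pol} W. Politarczyk. Rigidity of linking forms of higher branched covers. arXiv:2612.12781, 2026.

\bibitem[Pop23]{Pop} D. Popovi\'c. Link Floer homology splits into snake complexes and local systems. arXiv preprint, 2023.

\bibitem[QSS79]{QSS} H.-G. Quebbemann, W. Scharlau, and M. Schulte. Quadratic and hermitian forms in additive and abelian categories. \emph{J. Algebra} 59 (1979), 264--289.

\bibitem[Rim59]{Rim} D.~S. Rim. Modules over finite groups. \emph{Ann. of Math.} 69 (1959), 700--712.

\bibitem[Sma62]{Sma} S. Smale. On the structure of 5-manifolds. \emph{Ann. of Math.} 75 (1962), 38--46.

\bibitem[Wal99]{Wal} C.~T.~C. Wall. \emph{Surgery on compact manifolds}, second edition. American Mathematical Society, 1999.

\bibitem[Was97]{Was} L.~C. Washington. \emph{Introduction to cyclotomic fields}, second edition. Springer, 1997.

\end{thebibliography}

\end{document}
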